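\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\N{{\mathbb N}}
\def\K{{\mathbb K}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cN{{\mathcal N}}
\def\cZ{{\mathcal Z}}
\def\phi{\varphi}
\def\leq{\leqslant}
\def\geq{\geqslant}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}

\title{Finite dimensional quadratic algebras\\ and the sharpness of the Golod--Shafarevich estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

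\begin{abstract}
An algebra with $n$ generators and $d\leq\frac{n^2}4$ quadratic relations is infinite dimensional by the Golod--Shafarevich estimate. We prove that this is sharp for every $n$ and over every field: a finite dimensional algebra can be defined by $\lfloor\frac{n^2}4\rfloor+1$ quadratic relations, each with at most three terms. In characteristic zero we also come close to Anick's conjecture on Hilbert series. For each $n$, we prove it for all but $O(n^{2/3})$ values of $d$. For the remaining values, we prove it in all but a bounded number of degrees.
\end{abstract}

\section{Introduction}

In what follows $\K$ is a field, $\N=\{1,2,\dots\}$ and $\K\langle Y\rangle$ is the free associative algebra on a set $Y$. A {\it quadratic algebra} $R$ is a quotient of a finitely generated free algebra by an ideal generated by homogeneous elements of degree $2$, called relations. We write $R_k$ for its component of degree $k$.

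Suppose that $R$ has $n$ generators and $d$ relations. Let $h_k$ be the $k$-th coefficient of the series $(1-nt+dt^2)^{-1}$, with the convention that $h_k=0$ from the first non-positive coefficient onwards. The Golod--Shafarevich estimate \cite{GS,PP} says that $\dim R_k\geq h_k$. For $k\geq2$,
$$
h_k>0\iff d<\phi_kn^2,\qquad\text{where}\quad \phi_k=\frac1{4\cos^2\frac\pi{k+1}}.
$$
The numbers $\phi_k$ decrease to $\frac14$, so $R$ is infinite dimensional if $d\leq\frac{n^2}4$. For larger $d$ we put
$$
\theta=\arccos\frac n{2\sqrt d}.
$$
Then $h_k>0$ exactly when $k+1<\pi/\theta$.

Anick \cite{An} conjectured that for all $n$ and $d$ some algebra satisfies $\dim R_k=h_k$ for every $k$, and proved this for $d\leq\frac{n^2}4$ and $d\geq\frac{n^2}2$. The conjecture predicts in particular that finite dimensional algebras exist as soon as $d>\frac{n^2}4$. Wisliceny \cite{Wi} found them with about $\frac{n^2+2n}4$ relations. Iyudu and Shkarin \cite{IS2} found them for all $d>\frac{n^2+n}4$. Their relations are monomials or differences of two monomials, and they showed that this bound is optimal for such relations. The range $\frac{n^2}4<d\leq\frac{n^2+n}4$ is left open in \cite{IS2} and again in \cite{IS4}. Our main result settles it.

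\begin{theorem}\label{main} Let $\K$ be any field and let $n,d\in\N$ satisfy $d>\frac{n^2}4$. Then there is a finite dimensional quadratic $\K$-algebra with $n$ generators and $d$ relations. For $d=\lfloor\frac{n^2}4\rfloor+1$, the relations can be chosen to have at most three terms each, with coefficients $\pm1$.
\end{theorem}

Hence the least number of relations of a finite dimensional quadratic algebra with $n$ generators is exactly $\lfloor\frac{n^2}4\rfloor+1$.

It is natural to ask next for the whole Hilbert series. Iyudu and Shkarin proved Anick's conjecture over infinite fields for $d\geq\frac{4(n^2+n)}9$ in \cite{IS1}, and constructed algebras with $R_5=0$ for $d\geq\frac{n^2}3$ in \cite{IS3}. For general $k$, they obtained $R_k=0$ with at most $\phi_kn^2+\frac{1+\phi_k}2n+\frac14$ relations \cite{IS4}. In characteristic zero we replace this linear error by a constant, and we do so on both sides of the threshold.

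\begin{theorem}\label{two} Let ${\rm char}\,\K=0$, $n\geq4$ and $\frac{n^2}4<d\leq n^2$. Then there is a quadratic $\K$-algebra $R$ with $n$ generators and $d$ relations such that $\dim R_k=h_k$ for every $k\geq2$ with $|d-\phi_kn^2|\geq2$.
\end{theorem}

When $d$ is very close to $\frac{n^2}4$, many of the numbers $\phi_kn^2$ lie near $d$. The next theorem deals with this situation.

\begin{theorem}\label{three} There is an absolute constant $C$ such that the algebra of Theorem~{\rm\ref{two}} can be chosen to satisfy also $\dim R_k=h_k$ whenever $|k-\pi/\theta|\geq C$.
\end{theorem}

\begin{corollary}\label{cor} Let ${\rm char}\,\K=0$ and $n\geq4$.

{\rm(a)} Anick's conjecture holds for all but $O(n^{2/3})$ values of $d$.

{\rm(b)} Among algebras with $n$ generators and $\lfloor\frac{n^2}4\rfloor+1$ quadratic relations, the least possible $k$ with $R_k=0$ is $\frac{\pi n}2+O(1)$ for even $n$ and $\frac{\pi n}{\sqrt3}+O(1)$ for odd $n$.
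\end{corollary}

We do not prove Anick's conjecture in full. Remark~\ref{left} describes what remains.

The proof of Theorem~\ref{main} is elementary and occupies Sections~\ref{sext} and~\ref{smain}. As in \cite[Section~4]{IS2}, we enlarge an algebra by new generators. The relations $uy=yw$, and their use for inserting powers of a new generator into old relations, come from there. The new ingredient is a rank argument, which allows us to add two generators at the smallest possible cost.

The other two theorems are proved independently of the first. We realize $R_k^*$ as the space of sections of a vector bundle on an elliptic curve. The slopes of these bundles are controlled by the wall-crossing theory of Minamide, Yanagida and Yoshioka \cite{MYY}. For the use of this theory in computing cohomology of general sheaves, see Coskun, Nuer and Yoshioka \cite{CNY}. Bundles on elliptic curves were used in a different way to construct graded algebras by Polishchuk \cite{Po}.

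\section{An extension by two generators}\label{sext}

In this section $R$ is a quadratic algebra with an $n$-element set $Y$ of generators and relations $f_1,\dots,f_d$. We assume that $R_N=0$ for some $N\in\N$.

\begin{definition}\label{ext} Let $u,w$ be two new letters. Let $g_1,\dots,g_d$ be linear combinations of degree $2$ monomials in $Y\cup\{u,w\}$, each monomial containing at most one letter from $Y$. The corresponding {\it extension} $\widetilde R$ of $R$ has generators $Y\cup\{u,w\}$ and the $d+n+1$ relations
$$
uw,\qquad uy-yw\quad(y\in Y),\qquad f_j-g_j\quad(1\leq j\leq d).
$$
\end{definition}

For $f=\sum_{x,y\in Y}\lambda_{xy}xy$ and $c\in\widetilde R$, put $f[c]=\sum\lambda_{xy}xcy$. We have $u^ky=yw^k$ in $\widetilde R$ for all $y\in Y$. Therefore
\begin{equation}\label{ins}
f_j[w^ku^l]=u^kf_jw^l=u^kg_jw^l\qquad\text{for all }k,l\geq0.
\end{equation}

\begin{lemma}\label{span} Every extension $\widetilde R$ is spanned by the monomials
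\begin{equation}\label{mon}
w^{k_0}y_1w^{k_1}\cdots y_sw^{k_s}u^l\qquad(0\leq s<N,\ \ y_i\in Y,\ \ k_i,l\geq0).
\end{equation}
\end{lemma}

\begin{proof} Let $F_s\subseteq\widetilde R$ be the span of the monomials with at most $s$ letters from $Y$. Since $uw=0$, the subalgebra $F_0$ is spanned by the elements $w^ku^l$. By (\ref{ins}), $f_j[c]\in F_1$ for every $c\in F_0$.

Fix $c_1,\dots,c_{N-1}\in F_0$ and consider the linear map
$$
\K\langle Y\rangle_N\to\widetilde R,\qquad y_1\cdots y_N\mapsto y_1c_1y_2\cdots c_{N-1}y_N.
$$
If $p,q$ are monomials, it sends $pf_jq$ into $F_{N-1}$. Such elements span $\K\langle Y\rangle_N$ because $R_N=0$. Hence $F_N=F_{N-1}$, and so $\widetilde R=F_{N-1}$. Finally, the equality $u^ly=yw^l$ removes every power of $u$ that stands in front of a letter from $Y$.
\end{proof}

For the rest of the section we assume that $f_1=ba$ with $a,b\in Y$ and that $f_2$ has at most two terms. We choose
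\begin{equation}\label{choice}
g_1=u^2+w^2,\qquad g_2=ua,\qquad g_j=0\ \ \text{for }j\geq3.
\end{equation}
For $k\geq1$, formula (\ref{ins}) then gives
\begin{equation}\label{ids}
bw^ka=u^{k+2},\qquad bu^ka=w^{k+2},\qquad bw^ku^ka=0,\qquad f_2[w^ku^k]=aw^{2k+1}.
\end{equation}

\begin{lemma}\label{rank} Let $M$ be a finite dimensional left $\widetilde R$-module. Denote by $\rho(x)$ the rank of $x\in\widetilde R$ acting on $M$, and put $s_k=\rho(u^k)+\rho(w^k)$. Then $s_{7K}\leq4s_K/K$ for every $K\in\N$.
\end{lemma}

\begin{proof} The sequence $s_k$ is non-increasing. We apply the Frobenius inequality
$$
\rho(xy)+\rho(yz)\leq\rho(y)+\rho(xyz)
$$
to the triples $(b,w^k,u^ka)$ and $(w^k,u^k,a)$. Since $bw^ku^ka=0$, we get
\begin{align*}
\rho(bw^k)+\rho(w^ku^ka)&\leq\rho(w^k),\\
\rho(w^ku^k)+\rho(u^ka)&\leq\rho(u^k)+\rho(w^ku^ka).
\end{align*}
By (\ref{ids}), $\rho(bw^k)\geq\rho(u^{k+2})$ and $\rho(u^ka)\geq\rho(w^{k+2})$. Adding the two inequalities, we obtain
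$$
\rho(w^ku^k)\leq s_k-s_{k+2}.
$$
Next, (\ref{ids}) gives $w^{2k+3}=bu^{2k+1}a=baw^{2k+1}=bf_2[w^ku^k]$. Thus $\rho(w^{2k+3})\leq2\rho(w^ku^k)$. Both $w^{2k+5}$ and $u^{2k+5}=bw^{2k+3}a$ have rank at most $\rho(w^{2k+3})$. Therefore
$$
s_{2k+5}\leq4(s_k-s_{k+2}).
$$
Sum this over the $K$ values $k=K,K+2,\dots,3K-2$. For each of them $2k+5\leq7K$, so $Ks_{7K}\leq4s_K$.
\end{proof}

\begin{theorem}\label{extfd} The extension $\widetilde R$ defined by $(\ref{choice})$ is finite dimensional.
\end{theorem}

\begin{proof} For $T\in\N$ consider the module $M=\widetilde R/\widetilde R_{>T}$. Let $K=7^j$. By Lemma~\ref{rank},
$$
s_K\leq2\cdot4^j\,7^{-j(j-1)/2}\dim M.
$$
The coefficient on the right decays faster than any power of $K$. Hence we can fix $j$, independently of $T$, so that $N(nK)^Ns_K\leq\frac12\dim M$.

A monomial (\ref{mon}) of degree at least $(N+1)K$ has an exponent which is at least $K$. Taking the first such exponent, we see that the monomial begins with $pw^K$ or $pu^K$. Here $p=w^{k_0}y_1\cdots y_sw^{k_s}$ with $s<N$ and all $k_i<K$. There are at most $N(nK)^N$ such $p$. By Lemma~\ref{span}, the part of $M$ of degree at least $(N+1)K$ lies in $\sum_p(pw^KM+pu^KM)$. So its dimension is at most $N(nK)^Ns_K\leq\frac12\dim M$.

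It follows that $\dim M\leq2\dim\widetilde R_{<(N+1)K}$ for every $T$. Hence $\widetilde R$ is finite dimensional.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{smain}

Two small algebras serve as the starting points.

\begin{lemma}\label{small} Over any field, the algebras
$$
\K\langle a,b\rangle/(ba,\ a^2-b^2)\qquad\text{and}\qquad\K\langle z,u,w\rangle/(uw,\ z^2-u^2,\ uz-zw-w^2)
$$
are finite dimensional.
\end{lemma}

\begin{proof} In the first algebra $ab^2=a^3=b^2a=0$ and $a^2b=b^3=ba^2=0$. All other monomials of degree $3$ contain $ba$.

In the second algebra put $y=z+w$. The relations become $uw=0$, $uy=yw$ and $y^2=yw+wy+u^2-w^2$. So this algebra is an extension of $\K\langle y\rangle/(y^2)$. By Lemma~\ref{span}, it suffices to show that $u$ and $w$ are nilpotent. We have $u^kz=u^ky=yw^k$ for $k\geq1$, and $u^2z=z^3=zu^2$. Hence $yw^3=u^2zw=zu^2w=0$, that is, $zw^3=-w^4$. Consequently
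$$
w^5=z^2w^3=u^2w^3=0\qquad\text{and}\qquad u^7=u^5z^2=yw^5z=0.\qedhere
$$
\end{proof}

Adding relations preserves finite dimensionality, so we may assume that $d=d_n=\lfloor\frac{n^2}4\rfloor+1$. For $n=1$ take $\K\langle x\rangle/(x^2)$.

For $n\geq2$ we prove the theorem together with the additional claim that one relation is a monomial and another has two terms. Lemma~\ref{small} covers $n=2$ and $n=3$. Suppose that $R$ is such an algebra with $n$ generators. Call its monomial relation $f_1$ and its two-term relation $f_2$. By Theorem~\ref{extfd}, the extension defined by (\ref{choice}) is finite dimensional. It has $n+2$ generators and $d_n+n+1=d_{n+2}$ relations. These have at most three terms and coefficients $\pm1$, and they include $uw$ and $uy-yw$. Theorem~\ref{main} follows by induction.

\section{A vanishing theorem on the square of an elliptic curve}\label{svan}

From now on $n\geq4$ and $\frac{n^2}4<d\leq n^2$. In particular, $d\geq n+1$.

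\begin{definition} A {\it gap} is an open interval with endpoints $e/r$ and $dr'/e'$, where $e,r,e',r'\in\N$ and $ee'-drr'=\pm1$. A rational number $m\in[1,d]$ is {\it admissible} if it lies in no gap.
\end{definition}

The endpoints of a gap are Farey neighbours. Hence a gap has length $1/(re')$ and contains no integer, and any two gaps are nested or disjoint. In particular, $1,\dots,d$ are admissible. For $x\in[1,n]$ let $x^\uparrow$ be the infimum of the admissible numbers greater than $x$. For $x\in(1,n]$ let $x^\downarrow$ be the supremum of the admissible numbers less than $x$.

\begin{lemma}\label{round} Each of the intervals $(x,x^\uparrow)$ and $(x^\downarrow,x)$ is empty or lies in a gap. In particular, $x^\uparrow\leq\frac d{d-1}x$ and $x^\downarrow\geq\frac{d-1}dx$.
\end{lemma}

\begin{proof} A rational point of such an interval lies in a gap. Since the lengths of gaps are reciprocals of integers, it lies in a maximal gap. The endpoints of a maximal gap lie in no gap, so they are admissible and do not belong to our interval. This proves the first claim. The second holds because the ratio of the endpoints of a gap is $1\pm\frac1{drr'}$.
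\end{proof}

Let $E$ be a complex elliptic curve without complex multiplication. Let $X=E\times E$, with projections $\pi_1,\pi_2$. Let $Z=\{(p_i,q_i):1\leq i\leq d\}\subset X$ be a very general set of $d$ points, with ideal sheaf $\cI_Z$. The slope of a bundle on $E$ is its degree divided by its rank.

\begin{proposition}\label{van} Let $m$ be admissible, and let $\cE,\cF$ be stable bundles on $E$ of slopes $\mu,\nu$.

{\rm(a)} If $\mu<m$ and $\nu<d/m$, then $H^0(X,\cI_Z\otimes(\cE\boxtimes\cF))=0$.

{\rm(b)} If $\mu>m$ and $\nu>d/m$, then $H^1(X,\cI_Z\otimes(\cE\boxtimes\cF))=0$.
\end{proposition}

The proof uses Bridgeland stability. On $\mathbb Z\oplus{\rm NS}(X)\oplus\mathbb Z$ consider the Mukai pairing
$$
\langle(\rho,\xi,a),(\rho',\xi',a')\rangle=\xi\xi'-\rho a'-\rho'a,
$$
and put $v=\ch(\cI_Z)=(1,0,-d)$. We need the following facts from \cite{Br,MYY}; see also \cite[Section~2]{CNY} and \cite{Yo}.

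\begin{itemize}
\item[(S1)] Each pair $(\beta,\omega)$ of real divisor classes with $\omega$ ample defines a stability condition with central charge $\cZ(F)=-\int e^{-\beta-i\omega}\ch(F)$. It depends continuously on the pair. A slope stable sheaf $F$ lies in its heart if $(c_1(F)-\beta\rk F)\omega>0$, and otherwise $F[1]$ does. There are no non-zero maps from a stable object to a stable object of smaller phase.

\item[(S2)] A simple semihomogeneous bundle is stable for every $(\beta,\omega)$.

\item[(S3)] A locally finite system of walls divides the space of pairs $(\beta,\omega)$ into chambers. Within a chamber the stable objects of class $v$ do not change, and they form an irreducible moduli space. Stability is Zariski open in families. If $\beta\omega<0$ and $t\gg0$, the stable objects of class $v$ for $(\beta,t\omega)$ are the ideal sheaves of colength $d$ twisted by elements of ${\rm Pic}^0(X)$.

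\item[(S4)] If two adjacent chambers have no common stable object of class $v$, then the wall between them is
$$
W_{v'}=\{(\beta,\omega):\cZ(v')\in\mathbb R\,\cZ(v)\}
$$
for some $v'$ with $\langle v',v'\rangle=0$ and $\langle v,v'\rangle=1$ \cite[Theorem~5.3.5]{MYY}.
\end{itemize}

There are countably many chambers. So we may assume that $\cI_Z$ is stable in every chamber in which the ideal sheaf of a general set of $d$ points is stable.

\begin{proof}[Proof of Proposition~{\rm\ref{van}}] The group ${\rm NS}(X)$ has a basis $D_1,D_2,\Delta$, where $D_i$ is a fibre of $\pi_i$ and $\Delta+D_1+D_2$ is the diagonal. The only non-zero products are $D_1D_2=1$ and $\Delta^2=-2$. Put $H=mD_1+\frac dmD_2$ and consider the ray $(\beta,\omega)=(-H,tH)$, $t>0$. With $\tau=1-it$, on this ray we have
$$
\cZ(v)=d(1-\tau^2)=d(t^2+2it).
$$

{\bf Step 1}: {\it the ray meets no wall $W_{v'}$ from} (S4). Write $\pm v'=(\rho,-xD_1-yD_2+\gamma\Delta,a)$ with $\rho\geq0$. The conditions on $v'$ say that
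$$
xy=\rho a+\gamma^2,\qquad a-d\rho=\pm1.
$$
Put $c=xd/m+ym$ and $A=a+d\rho$. Note that $A$ is odd. We have $\cZ(\pm v')-\rho\cZ(v)=-(A-c+ict)$. So if the ray meets $W_{v'}$, then $A=c(1+t^2/2)$ for some $t>0$. This forces $0<c/A<1$.

If $\rho=0$, then $|A|=1$ and $xy\geq0$. Since $1\leq m\leq d$, either $c=0$ or $|c|\geq1$, which is a contradiction.

If $\rho\geq1$, then $a$, $A$, $c$ and $xy$ are positive, and so $x,y>0$. Now
$$
4d(\rho a+\gamma^2)=4dxy\leq c^2<A^2=4d\rho a+1,
$$
whence $\gamma=0$. As $xy=\rho a$, there are $e,r,e',r'\in\N$ with $\rho=rr'$, $x=er'$, $y=re'$ and $a=ee'$. They satisfy $ee'-drr'=\pm1$. The inequality $c<A$ becomes $(rm-e)(e'm-dr')<0$. Thus $m$ lies in a gap, again a contradiction.

{\bf Step 2}: {\it comparison of phases.} The bundle $U=(\cE\boxtimes\cF)^\vee$ is simple and semihomogeneous, and
$$
\cZ(U)=-(\rk U)(m\tau-\mu)(d\tau/m-\nu).
$$
Let $t\to0$. The phase of $\cI_Z$ tends to $\frac12$. In case (a), $U$ lies in the heart and its phase tends to $1$. In case (b), $U[1]$ lies in the heart and its phase tends to $0$. Fix a small $t_1$ for which the phase of $\cI_Z$ is less than that of $U$ in case (a), and greater than that of $U[1]$ in case (b). Fix also $t_0\gg0$.

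By Step~1 and local finiteness, some neighbourhood of the segment $t_1\leq t\leq t_0$ meets no wall of the kind described in (S4). Perturb the segment inside this neighbourhood so that its ends lie in chambers and it crosses finitely many walls, one at a time. At each crossing a general stable object stays stable, by (S3) and (S4). Hence $\cI_Z$ is stable at a point near $(-H,t_1H)$ where the phase inequality still holds.

By (S1) and (S2), $\Hom(U,\cI_Z)=0$ in case (a) and $\Hom(\cI_Z,U[1])=0$ in case (b). The first group is the $H^0$ in question. The second is Serre dual to the $H^1$ in question.
\end{proof}

\section{Proof of Theorem~\ref{two}}\label{stwo}

It suffices to prove Theorems~\ref{two} and~\ref{three} over $\mathbb C$. Indeed, by the Golod--Shafarevich estimate their conclusions amount to finitely many inequalities $\dim R_k\leq h_k$. These define a Zariski open set, over $\mathbb Q$, in the affine space of $d$-tuples of relations. If this set is non-empty, it has a rational point.

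Let $L$ be a line bundle of degree $n$ on $E$ and let $V=H^0(L)^*$. Evaluation at $p\in E$ gives a vector ${\rm ev}_p\in V$, defined up to a scalar. Let $R$ be the quotient of the tensor algebra of $V$ by the $d$ relations
$$
{\rm ev}_{p_i}\otimes{\rm ev}_{q_i},\qquad1\leq i\leq d.
$$
Define vector bundles on $E$ by $\cE_1=L$ and
\begin{equation}\label{Ek}
\cE_{k+1}=L\otimes\pi_{2*}(\cI_Z\otimes\pi_1^*\cE_k)=\ker\Bigl(H^0(\cE_k)\otimes L\to\bigoplus_{i=1}^d\cE_k|_{p_i}\otimes L|_{q_i}\Bigr).
\end{equation}
By the projection formula, every bundle $\cF$ on $E$ satisfies
\begin{equation}\label{proj}
\Hom(L\otimes\cF^\vee,\cE_{k+1})=H^0(X,\cI_Z\otimes(\cE_k\boxtimes\cF)).
\end{equation}

\begin{lemma}\label{dual} $H^0(\cE_k)=R_k^*$ for every $k\in\N$.
\end{lemma}

\begin{proof} The space $R_k^*\subseteq H^0(L)^{\otimes k}$ consists of the sections on $E^k$ that vanish whenever two consecutive coordinates form a point of $Z$. For $k\geq2$, the inclusion $\cE_k\subseteq H^0(\cE_{k-1})\otimes L$ is an equality at each $p_i$, because $p_i\neq q_j$ for all $j$. Hence $H^0(\cE_{k+1})$ consists of the elements of $H^0(\cE_k)\otimes H^0(L)$ that vanish whenever the last two coordinates form a point of $Z$. The lemma follows by induction.
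\end{proof}

If $\cE_k\neq0$, let $\mu_k^+$ and $\mu_k^-$ be its largest and smallest Harder--Narasimhan slopes. Since $\cE_k$ is a subsheaf of a direct sum of copies of $L$, both are at most $n$. Put $\Phi(x)=n-d/x$.

\begin{lemma}\label{step} {\rm(a)} If $R_{k+1}\neq0$, then $\mu_k^+\geq1$ and $0\leq\mu_{k+1}^+\leq\Phi((\mu_k^+)^\uparrow)$.

{\rm(b)} If $\cE_k\neq0$ and $\mu_k^->1$, then $\mu_{k+1}^-\geq\Phi((\mu_k^-)^\downarrow)$ and
$$
\rk\cE_{k+1}=\deg\cE_k,\qquad\deg\cE_{k+1}=n\deg\cE_k-d\rk\cE_k.
$$
\end{lemma}

\begin{proof} (a) Since $H^0(\cE_{k+1})\neq0$, we have $\mu_{k+1}^+\geq0$. Let $m>\mu_k^+$ be admissible. Then $\cE_k$ has a filtration whose factors are stable of slopes less than $m$. By (\ref{proj}) and Proposition~\ref{van}(a), $\cE_{k+1}$ has no stable subsheaf of slope greater than $\Phi(m)$. So $\mu_{k+1}^+\leq\Phi(m)$. If $\mu_k^+<1$, we could take $m=1$, but $\Phi(1)<0$. Hence $\mu_k^+\geq1$, and we take the infimum over $m$.

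(b) Let $m<\mu_k^-$ be admissible and let $\cF$ be stable of slope greater than $d/m$. Proposition~\ref{van}(b) gives $H^1(\cI_Z\otimes(\cE_k\boxtimes\cF))=0$. As $H^1(\cE_k)=0$, the sheaf $L\otimes R^1\pi_{2*}(\cI_Z\otimes\pi_1^*\cE_k)$ is the cokernel of the map in (\ref{Ek}), and so has finite length. By the Leray spectral sequence, this cokernel is zero and
$$
H^1(\cE_{k+1}\otimes L^{-1}\otimes\cF)=0.
$$
The first fact, together with $h^0(\cE_k)=\deg\cE_k$, gives the rank and the degree of $\cE_{k+1}$. The second shows that $\cE_{k+1}$ has no stable quotient $Q$ of slope less than $\Phi(m)$: take $\cF=L\otimes Q^\vee$ and note that $H^1(Q\otimes Q^\vee)\neq0$. It remains to take the supremum over $m$.
\end{proof}

The formulas in (b) are the recursion for the coefficients of $(1-nt+dt^2)^{-1}$, and a bundle with all slopes positive has $h^0=\deg>0$. Therefore
\begin{equation}\label{exact}
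\text{if }\mu_j^->1\text{ for all }j<k\text{ and }\mu_k^->0,\text{ then }\dim R_k=h_k.
\end{equation}

We can now prove Theorem~\ref{two}. For real $c>0$ put $x_1(c)=n$ and $x_{j+1}(c)=n-c/x_j(c)$. These are the ratios of consecutive coefficients of $(1-nt+ct^2)^{-1}$. If $c\leq\frac{n^2}4$, they are all positive. Otherwise
$$
x_j(c)=\sqrt c\,\frac{\sin(j+1)\theta_c}{\sin j\theta_c},\qquad\text{where }\cos\theta_c=\frac n{2\sqrt c}.
$$
Hence $x_1(c),\dots,x_k(c)$ are all positive if $c<\phi_kn^2$. Conversely, if $x_1(c),\dots,x_{k-1}(c)>0$ and $x_k(c)\geq0$, then $c\leq\phi_kn^2$.

Suppose that $R_k\neq0$. By Lemmas~\ref{round} and~\ref{step}(a), $\mu_{j+1}^+\leq n-(d-1)/\mu_j^+$ for $j<k$. By induction, $x_j(d-1)\geq\mu_j^+$ for $j\leq k$, and so $d-1\leq\phi_kn^2$. Thus
\begin{equation}\label{plusone}
R_k=0\qquad\text{whenever}\quad d>\phi_kn^2+1.
\end{equation}

Suppose now that $d\leq\phi_kn^2-2$, and put $c=\frac{d^2}{d-1}<d+2$. Then $x_1(c),\dots,x_k(c)$ are positive, so $x_j(c)>c/n>1$ for $j<k$. By Lemmas~\ref{round} and~\ref{step}(b), $\mu_{j+1}^-\geq n-c/\mu_j^-$ as long as $\mu_j^->1$. By induction, $\mu_j^-\geq x_j(c)$ for $j\leq k$. Now (\ref{exact}) gives $\dim R_k=h_k$, and Theorem~\ref{two} is proved.

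\section{Proof of Theorem~\ref{three}}

We keep the algebra $R$ of Section~\ref{stwo} and take $L$ general, choosing it after $Z$. Let $\alpha=\sqrt d\,e^{i\theta}$, so that $\alpha^2=n\alpha-d$. Since $4d-n^2\geq3$, we have ${\rm Im}\,\alpha\geq\frac{\sqrt3}2$.

For real $x$ put $\vartheta(x)=\arg(x-\bar\alpha)\in(0,\pi)$. This is a decreasing function of $x$. The identity $\Phi(x)-\bar\alpha=\alpha(x-\bar\alpha)/x$ gives
\begin{equation}\label{rot}
\vartheta(\Phi(x))=\vartheta(x)+\theta\quad(x>0),\qquad\vartheta(n)=\theta,\qquad\vartheta(d/n)=\pi-2\theta,\qquad\vartheta(0)=\pi-\theta.
\end{equation}
By the {\it angle} of an interval we mean the length of its image under $\vartheta$. Put $\psi=\theta/(\sqrt d-1)$, so that $\psi<\theta$. Call a gap {\it long} if it has the form $(e,d/e')$ with $e,e'\in\N$, $e+e'=n$ and $ee'=d-1$. There are at most two long gaps.

\begin{lemma}\label{angle} A long gap has angle $\theta$. Every other gap has angle at most $\psi$.
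\end{lemma}

\begin{proof} The first claim follows from $\Phi(d/e')=e$ and (\ref{rot}).

Consider any gap, with endpoints $e/r$ and $dr'/e'$ and angle $\ell$. It subtends the angle $\ell$ at $\bar\alpha$. Its length is at most $1$, so $\ell$ is acute. Computing the area of this triangle in two ways, we get $\sin\ell=|\zeta|^{-1}\sin\theta$, where
$$
\zeta=(e-r\alpha)(e'-r'\alpha)=\pm1+j\alpha,\qquad j=nrr'-er'-e'r.
$$
If $j\neq0$, then $|\zeta|\geq\sqrt d-1$. By concavity of the sine, $\ell\leq\psi$.

If $j=0$, both factors of $\zeta$ are units of $\mathbb Z[\alpha]$ and so have modulus $1$. This forces $r=r'=1$, and then $e+e'=n$. Since $ee'\leq\frac{n^2}4<d$, we have $ee'=d-1$, and the gap is long.
\end{proof}

In particular, long gaps are maximal and their endpoints are admissible. The next lemma shows that the slopes cannot stay in a long gap.

\begin{lemma}\label{escape} Let $(e,d/e')$ be a long gap. There is no $j$ with $\mu_j^+<d/e'$ and $\mu_{j+1}^+=\mu_{j+2}^+=e$.
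\end{lemma}

\begin{proof} Let $\Sigma$ be the set of pairs $(P,P')$ of line bundles on $E$, of degrees $e$ and $e'$, with $H^0(\cI_Z\otimes(P\boxtimes P'))\neq0$. The divisors in all the systems $|P\boxtimes P'|$ form a family of dimension $2+(ee'-1)=d$. Only finitely many of them contain $d$ general points, so $\Sigma$ is finite. Let $\Sigma_1$ and $\Sigma_2$ be its two projections. As $L$ is general, it is not of the form $P\otimes P''$ with $P\in\Sigma_1$ and $P''\in\Sigma_2$.

For $P'$ of degree $e'$ put $\cN(P')=\pi_{1*}(\cI_Z\otimes\pi_2^*P')$. This bundle has rank $e'$ and degree $-d=-ee'-1$. For every bundle $\cE$ on $E$,
$$
\Hom(\cE^\vee,\cN(P'))=H^0(\cI_Z\otimes(\cE\boxtimes P')).
$$
By Proposition~\ref{van}(a) with $m=e$, every subsheaf of $\cN(P')$ has slope at most $-e$. A subsheaf of slope greater than $-d/e'=-e-1/e'$ has rank at most $e'$, so its slope is exactly $-e$.

We use the following consequence of Atiyah's classification \cite{At}. The Jordan--H\"older factors of a semistable bundle of integer slope on $E$ are line bundles, and each of them is also a subbundle. In particular, if $\cN(P')$ is not semistable, it contains a line bundle of degree $-e$, and so $P'\in\Sigma_2$.

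Suppose that $j$ exists. Then $\cE_{j+2}$ contains $L\otimes P'^{-1}$ for some $P'$ of degree $e'$. By (\ref{proj}), there is a non-zero map $\cE_{j+1}^\vee\to\cN(P')$. All quotients of its source have slope at least $-e$, so its image is semistable of slope $-e$. Take a line subbundle $P^{-1}$ of degree $-e$ in this image. Then $P\in\Sigma_1$. Moreover, $P$ is a Jordan--H\"older factor of the maximal subbundle of slope $e$ in $\cE_{j+1}$, and hence $P\subset\cE_{j+1}$.

Put $P''=L\otimes P^{-1}$. By (\ref{proj}) again, there is a non-zero map $\cE_j^\vee\to\cN(P'')$. Its image has slope at least $-\mu_j^+>-d/e'$. So $\cN(P'')$ is not semistable and $P''\in\Sigma_2$. This contradicts the choice of $L$.
\end{proof}

We turn to the proof of Theorem~\ref{three}. Since $\theta\geq\sin\theta\geq\frac{\sqrt3}{2\sqrt d}$ and $d\geq5$, the ratio $\psi/\theta^2$ is bounded and $\psi/\theta$ is bounded away from $1$. Hence
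\begin{equation}\label{O1}
\frac\pi{\theta\pm\psi}=\frac\pi\theta+O(1)
\end{equation}
with an absolute implied constant.

{\bf Large degrees.} Suppose that $R_k\neq0$, and let $j<k$. If $\mu_j^+\in[e,d/e')$ for some long gap $(e,d/e')$, then $\mu_{j+1}^+\leq e$ by Lemma~\ref{step}(a). Otherwise Lemmas~\ref{round}, \ref{step}(a) and~\ref{angle} give
$$
\vartheta(\mu_{j+1}^+)\geq\vartheta(\mu_j^+)+\theta-\psi.
$$
In both cases $\mu_{j+1}^+\leq\mu_j^+$. By Lemma~\ref{escape}, the first case occurs at most twice for each long gap, and so at most four times in all. Since $\mu_k^+\geq0$,
$$
\theta+(k-5)(\theta-\psi)\leq\vartheta(\mu_k^+)\leq\pi-\theta.
$$
By (\ref{O1}), $k\leq\pi/\theta+O(1)$.

{\bf Small degrees.} Put $y_1=n$ and $y_{j+1}=\Phi(y_j^\downarrow)$ for as long as $y_j>1$. The map $x\mapsto x^\downarrow$ is non-decreasing, so Lemma~\ref{step}(b) gives $\mu_j^-\geq y_j$. By Lemmas~\ref{round} and~\ref{angle}, the increment $\vartheta(y_{j+1})-\vartheta(y_j)$ lies in $[\theta,2\theta]$. It is at most $\theta+\psi$ unless $y_j\in(e,d/e']$ for a long gap. Such a half-open interval has angle $\theta$, so it is visited at most once. Therefore
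$$
\vartheta(y_j)\leq j(\theta+\psi)+2\theta.
$$
Suppose that $k(\theta+\psi)<\pi-3\theta$. Then (\ref{rot}) shows inductively that $y_j>d/n>1$ for $j<k$, and that $y_k>0$. By (\ref{exact}), $\dim R_k=h_k$. By (\ref{O1}), this covers all $k\leq\pi/\theta-O(1)$. Theorem~\ref{three} is proved.

\begin{proof}[Proof of Corollary~{\rm\ref{cor}}] (a) The case $d\leq\frac{n^2}4$ is due to Anick. For larger $d$, by Theorem~\ref{two} the conjecture can fail only if $|d-\phi_kn^2|<2$ for some $k$. Each $k\leq n^{2/3}$ accounts for at most four values of $d$. For $k>n^{2/3}$ we have
$$
\phi_kn^2-\frac{n^2}4=\frac{n^2}4\tan^2\frac\pi{k+1}=O(n^{2/3}),
$$
so these $k$ together account for $O(n^{2/3})$ values of $d$.

(b) By Theorem~\ref{three} and the Golod--Shafarevich estimate, the least $k$ is $\pi/\theta+O(1)$. Here $\tan\theta=2/n$ for even $n$ and $\tan\theta=\sqrt3/n$ for odd $n$.
\end{proof}

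\bigskip

We end with some remarks.

\begin{remark} For $n\geq5$, the number of terms in Theorem~\ref{main} cannot be reduced to two, whatever the coefficients. Indeed, as observed in \cite[Section~2]{IS2}, in a finite dimensional algebra one of $xy$ and $yx$ must occur in some relation for all generators $x,y$. With two-term relations this requires $d\geq\frac{n^2+n}4$, which exceeds $\lfloor\frac{n^2}4\rfloor+1$.
\end{remark}

\begin{remark}\label{left} It is conjectured in \cite{IS4} that $R_k=0$ can be achieved whenever $d\geq\phi_kn^2$. In characteristic zero and for $n\geq4$, (\ref{plusone}) proves this up to one additional relation (two if $\phi_kn^2$ is an integer). For such $n$ and $\K$, our results leave Anick's conjecture undecided only in those degrees $k$ which satisfy both $|d-\phi_kn^2|<2$ and $|k-\pi/\theta|<C$. We do not know how to remove this loss. In positive characteristic we have proved only Theorem~\ref{main}, and its proof gives a very weak bound on the order of nilpotency.
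\end{remark}

\begin{question} Over an arbitrary field, can $\lfloor\frac{n^2}4\rfloor+1$ relations with at most three terms each define an algebra with $n$ generators and $R_k=0$ for some $k=O(n)$?
\end{question}

\end{document}
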